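\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\ep}{\epsilon}
\newcommand{\be}{\mathbf e}

\begin{document}

\title[The critical index for the special Hermite expansion]{The critical index of Bochner-Riesz means for the special Hermite expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $L^p$ convergence of the Bochner-Riesz means of the twisted Laplacian on $\R^{2d}$, $d\ge2$. The critical index was expected to be the Euclidean one, which vanishes for $|1/p-1/2|\le 1/(4d)$. We prove that on this whole interval it equals one fifth of the Euclidean index in dimension $2d+1$. In particular, it is $1/(20d)$ at $p=4d/(2d-1)$. We also prove that the Euclidean index is correct for $|1/p-1/2|\ge 2/(8d-3)$. All estimates are global. The upper bounds use the recent local smoothing theorem for the Euclidean wave equation.
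\end{abstract}

\maketitle

\section{Introduction}

Identify $\mathbb C^d$ with $\R^{2d}$, and let $J$ be multiplication by $i$. With $D=-i\nabla$, the twisted Laplacian is
\[
\cL=|D+\tfrac12Jz|^2=-\Delta+\tfrac14|z|^2+Jz\cdot D .
\]
It is the Hamiltonian of a charged particle in a constant magnetic field. Its spectrum is $2\mathbb N_0+d$, and its eigenspaces are spanned by the special Hermite functions \cite{Th93}. We write $\Pi_\mu$ for the projection onto the eigenspace with eigenvalue $\mu$.

\subsection{Bochner-Riesz means for the special Hermite expansion}
The expansion $f=\sum_\mu\Pi_\mu f$ can diverge in $L^p$ when $p\ne2$, so one considers the means
\[
S^\delta_\lambda(\cL)=\sum_\mu\Big(1-\frac\mu\lambda\Big)_+^\delta\Pi_\mu .
\]
The problem is to find the \emph{critical index} $\delta_{\cL}(p)$, the infimum of those $\delta\ge0$ for which the $L^p$ operator norms satisfy
\begin{equation}\label{unif}
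\sup_{\lambda>0}\|S_\lambda^\delta(\cL)\|_p<\infty .
\end{equation}
Put
\[
\kappa_p=\Big|\frac1p-\frac12\Big|,\qquad \delta(m,p)=\max\Big\{m\kappa_p-\frac12,\,0\Big\}.
\]
Transplantation \cite{KST} gives $\delta_\cL(p)\ge\delta(2d,p)$, and this has been the expected answer (see \cite[Section 1.2]{LR}).

\begin{conj}\label{conj}
$\delta_\cL(p)=\delta(2d,p)$ for $1\le p\le\infty$.
\end{conj}

After work of Thangavelu \cite{Th93,Th98}, Stempak and Zienkiewicz \cite{SZ} proved this for $\kappa_p>1/(2d+1)$. They used an $L^2$--$L^p$ bound for $\Pi_\mu$, which fails for $\kappa_p<1/(2d+1)$ by a result of Koch and Ricci \cite{KR}. Lee and Ryu \cite{LR} applied the oscillatory integral theorem of \cite{GHI} and reached $\kappa_p>1/(3d+1)$ for a localized operator. Jeong, Lee and Ryu \cite{JLR} proved Conjecture \ref{conj} for $d=1$.

A recent preprint of OpenAI \cite{OAI} proves the local smoothing conjecture, and with it the classical Bochner-Riesz conjecture, in all dimensions. Zhang \cite{Zh} deduced the Bochner-Riesz conjecture on the sphere from it. For $\cL$ with $d\ge2$ the answer turns out to be different.

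\begin{thm}\label{main}
Let $d\ge2$ and $1\le p\le\infty$. Then
\[
\delta_\cL(p)=\begin{cases}\ \frac15\,\delta(2d+1,p), & \kappa_p\le \frac1{4d},\\[3pt] \ \delta(2d,p), &\kappa_p\ge\frac2{8d-3}.\end{cases}
\]
For the remaining $p$ we have
\[
\max\big\{\delta(2d,p),\tfrac15\delta(2d+1,p)\big\}\le\delta_\cL(p)\le\delta(2d,p)+\tfrac1{20d}.
\]
\end{thm}

Thus Conjecture \ref{conj} is true if $\kappa_p\le\frac1{4d+2}$ or $\kappa_p\ge\frac2{8d-3}$, and false if $\frac1{4d+2}<\kappa_p<\frac2{8d-1}$. For $d\ge3$ the range $\kappa_p\ge\frac2{8d-3}$ is larger than that of \cite{LR}, and no localization is needed. Since the special Hermite functions span a dense subspace of $L^p$, $p<\infty$, we obtain the following at the Euclidean critical exponents.

\begin{cor}
Let $d\ge2$ and $p=4d/(2d\pm1)$. Then $S_\lambda^\delta(\cL)f\to f$ in $L^p$ for every $f\in L^p$ if $\delta>1/(20d)$. This fails if $\delta<1/(20d)$.
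\end{cor}

Theorem \ref{main} falls short of a full solution. It does not determine the index for $\frac1{4d}<\kappa_p<\frac2{8d-3}$, an interval of length $O(d^{-2})$ on which we expect the lower bound to be correct. The upper bounds depend on the preprint \cite{OAI} through statement (E1) below. The lower bounds do not depend on it.

\subsubsection*{\bf Our approach}
The classical orbits of $\cL$ are circles, and we compare them with straight lines in two ways.

First, the lens transform maps them exactly to lines in $\R^{2d+1}$. This works for all times but costs one dimension. Lifts of curved Kakeya problems to straight ones are studied by Nadjimzadah \cite{Na}.

Second, for short times $\rho$ the orbits agree, up to errors of order $\rho^3$, with light rays seen from a rotating frame. This costs no dimension, but it only controls local $L^2$ averages at the scale of the error. We show that for $q<2$ the $L^q$ norm of a solution controls such averages at the scale of its wave packets (Proposition \ref{flat}). This is a relative of the reverse square function estimate, for which see Temur \cite{Te}. Alternating these two facts extends the Euclidean bounds up to time $\lambda^{-1/5}$, and the first comparison takes over from there.

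The lower bound is a Kakeya compression at the same time scale, in the tradition of Bourgain \cite{B91}; see also \cite{GWZ}. For the second range in Theorem \ref{main} we use the weak interaction of distant balls, as in Tao's $\ep$-removal argument \cite{T99} and Wolff's two-ends method \cite{W01}.

\subsubsection*{\bf Notation}
\begin{itemize}
\item We put $n=2d\ge4$, $p_m=2m/(m-1)$ and $q=p_n'=2n/(n+1)$.
\item We take $\lambda$ large and set $K=\lambda^\eta$, where $\eta>0$ is arbitrarily small. We write $A\lessapprox B$ if $A\le C_\eta K^CB$ with $C$ independent of $\eta$.
\item A term is \emph{negligible} if it is $O(\lambda^{-N})$ for every $N$ in the norm at hand.
\item $\beta_0\in C_c^\infty((-1,1))$ is even and equals $1$ on $[-\frac12,\frac12]$.
\end{itemize}

\section{Bochner-Riesz means for the special Hermite expansion: Proof of Theorem \ref{main}}

This section proves the upper bounds, apart from two propositions which are proved in Section \ref{sec3}. The lower bounds are in Section \ref{sec4}.

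\subsection{Estimates for the Laplacian}
We use the following for all $m\ge2$, $R\ge1$ and $\ep>0$. The first is \cite[Theorem 1.1]{OAI}. The others are its classical consequences; see \cite{T99} and the references there.

\begin{itemize}
\item[(E1)] If $\beta\in C_c^\infty((0,\infty))$, then
\[\|e^{i\tau|D|}\beta(|D|/R)f\|_{L^{p_m}(\R^m\times[-1,1])}\lesssim R^\ep\|f\|_{p_m}.\]
\item[(E2)] On $L^p(\R^m)$ we have $\|\chi(R(|D|^2-1))\|_p\lesssim R^{\delta(m,p)+\ep}$, uniformly for $\chi$ in bounded subsets of $\mathcal S(\R)$.
\item[(E3)] Let $\mathcal Ef(y,\sigma)=\int_{\R^n} e^{i(y\cdot\xi+\sigma|\xi|^2)}f(\xi)d\xi$. If $f$ is supported in the unit ball, then $\|\mathcal Ef\|_{L^{p_{n+1}}(B(0,R))}\lesssim R^\ep\|f\|_{p_{n+1}}$.
\item[(E4)] Let $\{\tau\}$ be tubes in $\R^m$ of length $1$ and radius $1/R$, with $|E\cap\tau|\ge\theta|\tau|$. Then $|\bigcup\tau|\lesssim R^\ep\theta^{-m}|E|$. If the directions are $1/R$-separated, then also $\sum|\tau|\lesssim R^\ep\theta^{-m}|E|$.
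\end{itemize}

\subsection{Decomposition of $S_\lambda^\delta(\cL)$}
For $\chi\in C_c^\infty(\R)$ and $\lambda^{-1}\le\rho\le1$ put
\[
[\chi]_\rho=\chi(\rho(\cL-\lambda)),\qquad \Lambda=\lambda\rho,\qquad L=\sqrt\lambda\,\rho .
\]
All our estimates are uniform for $\chi$ in bounded subsets of $C_c^\infty$. Since $[\chi]_\rho^*=[\bar\chi]_\rho$, we may pass freely between $p$ and $p'$.

\begin{thm}\label{key}
For every $\ep>0$,
\begin{align}
\|[\chi]_\rho\|_{p_{n+1}}&\lesssim\Lambda^\ep,\label{ka}\\
\|[\chi]_\rho\|_{p_n}&\lesssim\Lambda^{\frac1{10n}+\ep},\label{kb}\\
\|[\chi]_\rho\|_p&\lesssim\Lambda^{\delta(n,p)+\ep}\quad\text{if }\kappa_p\ge\tfrac2{4n-3}.\label{kc}
\end{align}
\end{thm}

\begin{proof}[Proof of the upper bounds in Theorem \ref{main}]
Let $\gamma$ be the asserted upper bound for $\delta_\cL(p)$. Note that $\delta(n+1,p_n)=1/(2n)$. Interpolating \eqref{ka}--\eqref{kc} and the $L^2$ bound gives $\|[\chi]_\rho\|_p\lesssim\Lambda^{\gamma+\ep}$.

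A dyadic partition of unity gives $S^\delta_\lambda(\cL)=\sum_{j\ge0}2^{-j\delta}\chi(2^j\lambda^{-1}(\cL-\lambda))$ with a fixed $\chi$ supported in $[-2,-\frac12]$. For $\delta>\gamma$ the terms with $2^j\le\lambda$ are summable. The others add up to $O(\lambda^{-\delta})\Pi_\mu$ for at most one eigenvalue $\mu\in[\lambda-2,\lambda)$. The case $\rho=1$ gives $\|\Pi_\mu\|_p\lesssim\lambda^{\gamma+\ep}$.
\end{proof}

\subsection{The propagator and further reductions}
The operators $-\Delta+|z|^2/4$ and $Jz\cdot D$ commute, and the second generates the rotations $e^{tJ}$. Hence Mehler's formula, in the form of the lens transform, gives for $|t|<\pi/2$ and $s=\tan t$
\begin{equation}\label{lens}
\begin{aligned}
e^{-it\cL}f(z)&=(1+s^2)^{\frac n4}e^{-is|z|^2/4}\,(e^{is\Delta}f)((I-sJ)z)\\
&=(2\pi)^{-n}(1+s^2)^{\frac n4}\int e^{i(z\cdot\xi-s|\xi+Jz/2|^2)}\widehat f(\xi)\,d\xi .
\end{aligned}
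\end{equation}
Put $U(t)=e^{it(\lambda-\cL)}$. Then $U(t+\pi)$ is a unimodular multiple of $U(t)$, and
\begin{equation}\label{rep}
[\chi]_\rho=\frac1\rho\int\phi(t/\rho)U(t)\,dt,\qquad \widehat\phi=\chi .
\end{equation}

The twisted translations $\sigma_yf(z)=e^{-\frac i2Jy\cdot z}f(z-y)$ commute with $\cL$. We have $\Pi_\mu g=\int g(y)\sigma_y\varphi_\mu\,dy$, where $\varphi_\mu$ is a radial eigenfunction of $-\Delta+|z|^2/4$ with eigenvalue $\mu$, and $\|\varphi_\mu\|_\infty+\|\varphi_\mu\|_2^2\lesssim\mu^{d-1}$ (see \cite{Th93}). In particular,
\begin{equation}\label{phi}
\|z^\alpha\partial^\beta\varphi_\mu\|_2\lesssim\mu^{(d+|\alpha|+|\beta|)/2}.
\end{equation}
Inserting $\beta_0(t/\varrho)$ in \eqref{rep}, with $\varrho\ge K\rho$, changes the multiplier by $O(\lambda^{-N}(1+\rho|\mu-\lambda|)^{-N})$. So it changes the kernel by a uniformly negligible amount.

\begin{lem}\label{kernel}
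The kernel of $[\chi]_\rho$ is $\sigma_y\mathcal K(z)$, where $\|\mathcal K\|_2^2\lesssim\rho^{-1}\lambda^{d-1}$ and $|\mathcal K(z)|\lesssim_N\lambda^C(1+|z|/L)^{-N}$. Consequently $\|[\chi]_\rho\|_1\lessapprox\Lambda^{(n-1)/2}$.
\end{lem}

\begin{proof}
The $L^2$ bound follows from orthogonality, and clearly $|\mathcal K|\lesssim\lambda^d$. Let $F(\tau)=\chi(\rho(\tau^2-\lambda))$. Then $|\widehat F^{(j)}(t)|\lesssim\lambda^{(j+1)/2}(1+|t|/L)^{-N}$. Suppose $|z|=R\ge L$. By finite propagation speed for $\cos(t\sqrt\cL)$, the value $\mathcal K(z)$ is unchanged if $\widehat F$ is multiplied by $1-\beta_0(t/R)$. The new multiplier is $O(\lambda^C(R/L)^{-N}(1+\mu)^{-n})$ at the eigenvalue $\mu$, and we sum over $\mu$. The last assertion follows from the Cauchy-Schwarz inequality on $B(0,KL)$.
\end{proof}

Very short times are handled by comparing twisted and ordinary convolution, as in Cowling \cite{Co}.

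\begin{lem}\label{small}
If $\rho\le\lambda^{-3/4}$, then $\|[\chi]_\rho\|_p\lesssim\Lambda^{\delta(n,p)+\ep}$ for all $p$.
\end{lem}

\begin{proof}
Since $L\le\lambda^{-1/4}$, the kernel is negligible for $|z-y|\ge1$. By twisted translation it suffices to bound the operator on $L^p(B(0,2))$. Insert $\beta_0(\sqrt\lambda\,t)$ in \eqref{rep} and put $t=\arctan(\rho s)$. By \eqref{lens} the kernel becomes $e^{\frac i2Jz\cdot y}$ times that of $\widehat{\phi_1}(\rho(|D|^2-\lambda))$, where
\[
\phi_1(s)=\phi(t/\rho)\beta_0(\sqrt\lambda\,t)(1+\rho^2s^2)^{\frac n4-1}e^{i\lambda(t-\rho s)} .
\]
As $\lambda\rho^3\le1$, the functions $\phi_1$ are bounded in $\mathcal S$. Expand $e^{\frac i2Jz\cdot y}$ in a power series and apply (E2).
\end{proof}

From now on $\rho\ge\lambda^{-3/4}$, so factors $K^C$ can be absorbed in $\Lambda^\ep$. By Lemma \ref{kernel} and twisted translation, it suffices to estimate $[\chi]_\rho g$ on $B=B(0,2KL)$ for $g$ supported in $B(0,L)$.

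\begin{proof}[Proof of \eqref{ka}]
We argue as Rogers \cite{Ro} did for the free equation. Let $p=p_{n+1}$. By \eqref{lens},
\[
|U(t)g(z)|=|4\pi\sin t|^{-n/2}|\mathcal Eg(y,\sigma)|,\qquad y=-\frac{e^{-tJ}z}{2\sin t},\quad\sigma=\frac{\cot t}4 .
\]
Since $np/2=n+1$, we have $|U(t)g|^pdz\,dt=c(1+16\sigma^2)^{-1/2}|\mathcal Eg|^pdy\,d\sigma$. If $1+|\sigma|\sim2^k$ and $z\in B$, then $|y|\lesssim\lambda2^k$. The exponent $p$ is invariant under parabolic rescaling, so by (E3) this region contributes $O(2^{-k}(\lambda2^k)^\ep\|g\|_p^p)$. Summing over $2^k\gtrsim1/\varrho$ and using periodicity, we get
\[
\int_{|t|\le\varrho}\|U(t)g\|_{L^p(B)}^pdt\lessapprox\varrho\|g\|_p^p,\qquad\varrho\ge\rho .
\]
Now apply H\"older's inequality in \eqref{rep}.
\end{proof}

\subsection{Estimates when $\rho$ is smaller than $\lambda^{-1/5}$}
For $w>0$ let
\[
A_wf(z)=\Big(\frac1{|B(z,w)|}\int_{B(z,w)}|f|^2\Big)^{1/2}.
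\]
Then $\|A_wf\|_p\sim w^{\frac np-\frac n2}(\sum_Q\|f\|_{L^2(Q)}^p)^{1/p}$, where $Q$ runs over a grid of side $w$. So the norms for $p$ and $p'$ are dual. Since $q<2$,
\begin{equation}\label{mono}
\|f\|_q\lesssim\|A_wf\|_q\lesssim\|A_{w'}f\|_q,\qquad w\le2w'.
\end{equation}
The next two propositions are the main tools.

\begin{prop}\label{short}
Let $\lambda^{-3/4}\le\rho\le\lambda^{-1/5}$ and $w=\lambda^{-1/2}(1+\lambda\rho^3)$. Then $\|A_w[\chi]_\rho f\|_q\lessapprox\|A_wf\|_q$.
\end{prop}

\begin{prop}\label{flat}
Suppose that $\|x^\alpha\partial^\beta f\|_2\lesssim_{\alpha,\beta}\lambda^{C+|\alpha|+|\beta|}$ for all $\alpha,\beta$, and that $\int_{-1}^1\|e^{is\Delta}f\|_q^q\,ds\le1$. Then $\int_{-1}^1\|A_1e^{is\Delta}f\|_q^q\,ds\lessapprox1$.
\end{prop}

Call $a\in(\frac15,\frac34]$ \emph{admissible} if $\|[\chi]_r\|_q\lessapprox1$ for all $\chi$ and all $r\in[\lambda^{-1},\lambda^{-a}]$. Given $\chi$, fix a real $\chi_0\in C_c^\infty$ equal to $1$ on an interval containing $0$ and the support of $\chi$. For $r\le\rho$ we write
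\begin{equation}\label{u}
u=[\chi_0]_r\,g,\qquad \operatorname{supp}g\subset B(0,L),\quad\|g\|_q=1 .
\end{equation}
Then $[\chi]_\rho g=[\chi]_\rho u$.

\begin{lem}\label{sup}
If $a$ is admissible and $\lambda^{-1}\le r\le\lambda^{-a}$, then
\[\Big\|\sup_{|t|\le r/2}A_{\sqrt r}\,U(t)u\Big\|_q\lessapprox1.\]
\end{lem}

\begin{proof}
For $|t|\le r$ the function $U(t)u$ has the form \eqref{u} with $\chi_0(\sigma)$ replaced by $e^{-it\sigma/r}\chi_0(\sigma)$. So $\|U(t)u\|_q\lessapprox1$. By \eqref{lens} and \eqref{phi}, Proposition \ref{flat} applies to $K^{-C}r^{n/(2q)}u(\sqrt r\,\cdot)$. Using \eqref{lens} again we obtain
\[
\frac1r\int_{|t|\le r/2}\|A_{\sqrt r}\,U(t)u\|_q^q\,dt\lessapprox1 .
\]
The same holds for $r\partial_tU(t)u$, which corresponds to $-i\sigma\chi_0(\sigma)$. The fundamental theorem of calculus in $t$ finishes the proof.
\end{proof}

\begin{lem}\label{adm}
Every $a\in(\frac15,\frac34]$ is admissible.
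\end{lem}

\begin{proof}
By Lemma \ref{small}, $\frac34$ is admissible. Let $a$ be admissible and put $a'=(1+a)/6$ and $r=\lambda^{-a}$. If $r\le\rho\le\lambda^{-a'}$, then $w=\lambda^{-1/2}+\lambda^{1/2}\rho^3\le2\sqrt r$. By \eqref{mono}, Proposition \ref{short} and Lemma \ref{sup},
\[
\|[\chi]_\rho g\|_q\lesssim\|A_w[\chi]_\rho u\|_q\lessapprox\|A_wu\|_q\lesssim\|A_{\sqrt r}u\|_q\lessapprox1 .
\]
So $a'$ is admissible. The iterates of $a\mapsto(1+a)/6$ decrease to $\frac15$.
\end{proof}

\subsection{Wave packets and proof of \eqref{kb}}\label{packets}
Choose $\psi$ with $\widehat\psi\in C_c^\infty((-1,1)^n)$ and $\sum_{\nu\in\mathbb Z^n}|\widehat\psi(\xi-\nu)|^2=1$. The functions
\[
\psi_T(z)=r^{-\frac n4}e^{i\xi_T\cdot z}\psi\big((z-z_T)/\sqrt r\big),\qquad T=(z_T,\xi_T)\in r^{\frac12}\mathbb Z^n\times r^{-\frac12}\mathbb Z^n,
\]
form a Parseval frame. Thus $f=\sum\langle f,\psi_T\rangle\psi_T$ and $\sum|\langle f,\psi_T\rangle|^2=\|f\|_2^2$, and $\|\sum c_T\psi_T\|_2^2\le\sum|c_T|^2$ for any coefficients. Put
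\[
v_T=\xi_T+\tfrac12Jz_T,\quad z_T(t)=z_T+2\sin t\;e^{tJ}v_T,\quad W(t)=\sqrt r|\cos t|+\frac{|\sin t|}{\sqrt r}.
\]
Since $(I-sJ)z_T(t)=z_T+2s\xi_T$, formula \eqref{lens} gives, for all $t$,
\begin{equation}\label{decay}
|U(t)\psi_T(z)|\lesssim_NW(t)^{-\frac n2}\big(1+|z-z_T(t)|/W(t)\big)^{-N}.
\end{equation}
Let $\omega_T$ be the average over $|t|\le r/2$ of the uniform probability densities on the balls $B(z_T(t),K\sqrt r)$. We write $\omega_T(E)=\int_E\omega_T$.

\begin{lem}\label{atoms}
Let $a\in(\frac15,\frac34]$ and $\lambda^{-5/6}\le r\le\lambda^{-a}$. Let $u$ be as in \eqref{u} and $c_T=\langle u,\psi_T\rangle$. Then $u=e+\sum_ju_j$, where $\|[\chi]_\rho e\|_q\lesssim1$ and there are $O(\log\lambda)$ terms $u_j=\sum_{T\in\mathbb T_j}c_T\psi_T$. All $T\in\mathbb T_j$ satisfy
\begin{equation}\label{shell}
|z_T|\le\lambda^2,\qquad \big||v_T|-\sqrt\lambda\big|\le K/\sqrt r .
\end{equation}
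Moreover, there are sets $E_j$ and numbers $V_j\in[\lambda^{-C},\lambda^C]$ such that
\[
|E_j|\lessapprox V_j,\qquad\|u_j\|_2\lessapprox V_j^{-\frac1{2n}},\qquad\omega_T(E_j)\ge\tfrac12\quad(T\in\mathbb T_j).
\]
\end{lem}

\begin{proof}
By \eqref{phi}, the terms with $|z_T|+|\xi_T|>\lambda^2$ have negligible sum. After a twisted translation one sees that $\|(\cL-|v_T|^2)^N\psi_T\|_2\lesssim(|v_T|/\sqrt r+1/r)^N$. The spectrum of $u$ is within $C/r$ of $\lambda$. Hence $|c_T|\lesssim K^{-N}\|u\|_2$ when the second condition in \eqref{shell} fails. So we keep only the $T$ satisfying \eqref{shell}.

Let $G^2=\sum|c_T|^2\omega_T$. We have $c_T=\langle U(t)u,U(t)\psi_T\rangle$. By \eqref{decay} and Bessel's inequality, for $|t|\le r/2$ and up to a negligible term,
\[
\sum_{T:\,|z-z_T(t)|\le K\sqrt r}|c_T|^2\lesssim\int_{B(z,2K\sqrt r)}|U(t)u|^2 .
\]
Cover this ball by $O(K^n)$ balls of radius $\sqrt r$. Lemma \ref{sup} then gives $\|G\|_q\lessapprox1$.

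Let $E_j=\{G>2^j\}$ and $V_j=2^{-jq}$. Let $\mathbb T_j$ consist of the $T$ with $\omega_T(E_j)\ge\frac12>\omega_T(E_{j+1})$. Every $T$ with $c_T\neq0$ lies in one of these sets, and
\[
\sum_{T\in\mathbb T_j}|c_T|^2\le2\int_{G\le2^{j+1}}G^2\lessapprox2^{j(2-q)}=V_j^{-1/n}.
\]
Since $G\le\lambda^C$, only $2^j\le\lambda^C$ occurs. The terms with $2^j\le\lambda^{-C'}$, for large $C'$, go into $e$.
\end{proof}

\begin{proof}[Proof of \eqref{kb}]
Fix $a>\frac15$ close to $\frac15$, and let $r=\lambda^{-a}$. By Lemma \ref{adm} we may assume $\rho\ge r$. By \eqref{decay}, $U(t)u_j$ is negligible outside $X_j(t)=\bigcup_{T\in\mathbb T_j}B(z_T(t),KW(t))$. We claim that
\begin{equation}\label{supp}
\frac1\varrho\int_{|t|\le\varrho}|X_j(t)|\,dt\lessapprox(\varrho/r)^nV_j,\qquad\varrho\ge r .
\end{equation}

Use the coordinates $(y,s)=((I-sJ)z,\tan t)$, in which $dy\,ds=(1+s^2)^{\frac n2+1}dz\,dt$. The image $\widetilde E$ of $E_j\times[-\frac r2,\frac r2]$ has measure $\lessapprox rV_j$. Let $z\in B(z_T(t),KW(t))$ with $T\in\mathbb T_j$. Then $(y,s)$ lies on a line $y=z'+2s\xi'$ with $|z'-z_T|\le K\sqrt r$ and $|\xi'-\xi_T|\le K/(2\sqrt r)$.

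For $\varsigma\ge r$, take the tube of radius $4K\sqrt r$ about the part $|s|\le\varsigma$ of this line. It contains the images of the balls defining $\omega_T$. So $\widetilde E$ has density $\gtrsim r/\varsigma$ in it. Shrink $y$ by a power of $\lambda$ to make the slopes bounded, and apply (E4) with $m=n+1$. This gives
\[
\int_{|t|\le\arctan\varsigma}(1+s^2)^{\frac n2+1}|X_j(t)|\,dt\lessapprox(\varsigma/r)^{n+1+\eta}\,rV_j .
\]
For $\varrho\le1$ this is \eqref{supp}. Summing over dyadic $\varsigma\ge1$ bounds the integral of $|X_j(t)|$ over a period by $K^Cr^{-n}V_j$. So \eqref{supp} also holds for $\varrho>1$.

By \eqref{supp} and H\"older's inequality, for $1\le p\le2$ and $\varrho\ge r$,
\begin{equation}\label{Lp}
\frac1\varrho\int_{|t|\le\varrho}\|U(t)u_j\|_p\,dt\lessapprox(\varrho/r)^{n\kappa_p}V_j^{\frac1p-\frac1q}.
\end{equation}
Taking $p=1$ and using \eqref{rep}, we get
\[
\|[\chi]_\rho u_j\|_1\lessapprox(\rho/r)^{\frac n2}V_j^{1-\frac1q}.
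\]
Next let $q_1=p_{n+1}'$. By \eqref{Lp} with $\varrho=r$, there is $|t_0|\le r$ with $\|U(t_0)u_j\|_{q_1}\lessapprox V_j^{1/q_1-1/q}$. The estimate \eqref{ka} applies to $[\chi]_\rho U(-t_0)$, so
\[
\|[\chi]_\rho u_j\|_{q_1}\lessapprox V_j^{\frac1{q_1}-\frac1q}.
\]
Now $\frac1q=\theta+\frac{1-\theta}{q_1}$ with $\theta=n^{-2}$. H\"older's inequality gives
\[
\|[\chi]_\rho u_j\|_q\lessapprox(\rho/r)^{\frac1{2n}}\le\big(\lambda^{a-\frac15}\Lambda^{\frac15}\big)^{\frac1{2n}}.
\]
Summing in $j$ proves \eqref{kb}.
\end{proof}

\subsection{Functions of small support and proof of \eqref{kc}}
The loss in \eqref{kb} disappears when the support of $g$ is small.

\begin{lem}\label{sparse}
If $g$ is supported in $B(0,L)$, then
\[
\|[\chi]_\rho g\|_{L^q(B)}\lessapprox\|g\|_q+\lambda^{\frac{n-1}4}\Lambda^{-\frac{n-2}6}\|g\|_1 .
\]
\end{lem}

\begin{proof}
Let $\|g\|_q=1$. Put $M=\Lambda^{1/3}$, $r=\rho/M$ and $\ell=\sqrt\lambda\,r$. Then
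\[
\lambda^{-5/6}\le r\le\lambda^{-1/3},\qquad\lambda r=M^2,\qquad\ell=M\sqrt r=\rho/\sqrt r .
\]
We apply Lemma \ref{atoms}, and estimate the support and the $L^2$ norm of $[\chi]_\rho u_j$.

\emph{The support.} Group the $T\in\mathbb T_j$ by the grid cube $Q$ of side $\ell$ containing $z_T$ and the grid cube of side $r^{-1/2}$ containing $v_T$. For $|t|\le K\rho$ and $T,T'$ in one group, $W(t)+|z_T(t)-z_{T'}(t)|\lesssim K\ell$. So one group's contribution to $[\chi]_\rho u_j$ is negligible outside a set of measure $\lessapprox L\ell^{n-1}=M\ell^n$.

To count the groups, note that $\sqrt\lambda\,r^2\le\sqrt r$. Hence $\omega_T$ is supported in a straight tube $\tau_T\subset CQ$ with direction $v_T$, length $C\ell$ and radius $CK\sqrt r$. Also $\omega_T\lesssim1/|\tau_T|$, so $|E_j\cap\tau_T|\gtrsim|\tau_T|$. For fixed $Q$, at most $K^C$ groups have directions in one cap of radius $CK/M$. By the second part of (E4) with $m=n$, the number of groups belonging to $Q$ is $\lessapprox M^{n-1}\ell^{-n}|E_j\cap CQ|$. Summing over $Q$, we see that $[\chi]_\rho u_j$ is negligible outside a set of measure $\lessapprox M^nV_j$.

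\emph{The $L^2$ norm.} We claim that
\begin{equation}\label{far}
|\langle U(t)u_j,u_j\rangle|\lessapprox M^{-1}r^{-\frac n2}\|g\|_1^2\qquad\text{if }|\sin t|\ge10Kr .
\end{equation}
We have $c_T=\langle g,h_T\rangle$ with $h_T=[\chi_0]_r\psi_T$. So it suffices to bound
\begin{equation}\label{sum}
\sum_{T,T'\in\mathbb T_j}\overline{h_T(y)}\,h_{T'}(y')\,\langle U(t)\psi_T,\psi_{T'}\rangle
\end{equation}
uniformly in $y,y'$. The point $z_T(\cdot)$ moves with speed $\sim\sqrt\lambda$. So \eqref{rep} and \eqref{decay} give $|h_T|\lessapprox M^{-1}r^{-n/4}$.

By \eqref{rep} and \eqref{decay} again, a term in \eqref{sum} is negligible unless there are $|t_1|,|t_2|\le Kr$ such that
\[
|y-z_T(t_1)|+|y'-z_{T'}(t_2)|\lesssim K^2\sqrt r,\qquad|z_T(t+t_2)-z_{T'}(t_2)|\lesssim K|\sin t|/\sqrt r .
\]
Here we used $\langle U(t)\psi_T,\psi_{T'}\rangle=\langle U(t+t_2)\psi_T,U(t_2)\psi_{T'}\rangle$. Now $z_T(t')-z_T(t'')=2\sin(t'-t'')e^{(t'+t'')J}v_T$ and $\sqrt\lambda\,r\le r^{-1/2}$. Therefore
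\[
e^{-tJ}(y'-y)=2\sin(t+t_2-t_1)\big(v_T+O(K/\sqrt r)\big).
\]
With \eqref{shell}, this determines $\pm v_T$ up to $O(K/\sqrt r)$. It follows that $z_T$ is within $K^C\sqrt r$ of a fixed segment of length $CK\ell$. So only $K^CM$ indices $T$ occur, and by symmetry the same holds for $T'$. The frame bound shows that \eqref{sum} is $\lessapprox M\cdot M^{-2}r^{-n/2}$. This proves \eqref{far}.

Apply \eqref{rep} to $|\chi|^2$, and use the trivial bound when $|\sin t|<10Kr$. We get
\[
\|[\chi]_\rho u_j\|_2^2\lessapprox M^{-1}V_j^{-\frac1n}+\lambda^{\frac n2}M^{-n-1}\|g\|_1^2 .
\]
Finally $L=\lambda^{-1/2}M^3$, so H\"older's inequality gives
\[
\|[\chi]_\rho u_j\|_{L^q(B)}\lessapprox1+\min\{M^nV_j,L^n\}^{\frac1{2n}}\|[\chi]_\rho u_j\|_2\lessapprox1+\lambda^{\frac{n-1}4}M^{-\frac{n-2}2}\|g\|_1 .
\]
Summing in $j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of \eqref{kc}]
The case $p=1$ is in Lemma \ref{kernel}. Let $1<p<q$ with $\kappa_p\ge2/(4n-3)$, and let $\|g\|_p=1$. The part of $g$ where $|g|\notin[\lambda^{-C'},\lambda^{C'}]$ has $L^1$ norm smaller than any given power of $\lambda$ if $C'$ is large, so it is harmless. We split the rest into $O(\log\lambda)$ level sets. Thus it suffices to prove
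\[
\|[\chi]_\rho g\|_{L^p(B)}\lessapprox\Lambda^{\delta(n,p)}|Y|^{1/p}\qquad\text{for }|g|\le\mathbf 1_Y,\quad Y\subset B(0,L).
\]
Put $k=\lambda^{n/2}|Y|$ and $\nu=\frac{n(n-2)}{3(n-1)}$.

If $k\le\Lambda^\nu$, Lemma \ref{sparse} gives $\|[\chi]_\rho g\|_{L^q(B)}\lessapprox|Y|^{1/q}$. We combine this with $\|[\chi]_\rho g\|_1\lessapprox\Lambda^{(n-1)/2}|Y|$ by H\"older's inequality.

If $k>\Lambda^\nu$, then H\"older's inequality on $B$ and \eqref{kb} give
\[
\|[\chi]_\rho g\|_{L^p(B)}\lessapprox L^{n\kappa_p-\frac12}\Lambda^{\frac1{10n}}|Y|^{\frac1q}=\Lambda^{\frac1{10n}}k^{-(\kappa_p-\frac1{2n})}\Lambda^{\delta(n,p)}|Y|^{\frac1p}.
\]
This suffices, because $\nu(\kappa_p-\frac1{2n})\ge\frac{n-2}{2(n-1)(4n-3)}\ge\frac1{10n}$ for $n\ge4$.
\end{proof}

\section{Estimates for local $L^2$ averages: Proofs of Propositions \ref{short} and \ref{flat}}\label{sec3}

\subsection{Proof of Proposition \ref{short}}
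We need a standard fact about pseudodifferential operators.

\begin{lem}\label{psido}
Suppose $|\partial_z^\alpha\partial_\xi^\beta b|\le w^{|\beta|-|\alpha|}$ for $|\alpha|+|\beta|\le N_0(n)$. Then $\|A_wb(z,D)f\|_p\lesssim\|A_wf\|_p$ for $1\le p\le\infty$.
\end{lem}

\begin{proof}
By scaling, let $w=1$. The Calder\'on-Vaillancourt theorem bounds $b(z,D)$ and $(\Delta_\xi^nb)(z,D)$ on $L^2$. The kernel of the first is $\pm|z-y|^{-2n}$ times that of the second. On a product $Q\times Q'$ of separated unit cubes, expand a smooth extension of this factor in a Fourier series. This gives $\|\mathbf 1_Qb(z,D)\mathbf 1_{Q'}\|_2\lesssim(1+\operatorname{dist}(Q,Q'))^{-2n}$. Now use Young's inequality on $\ell^p(\mathbb Z^n)$.
\end{proof}

By duality we may prove the proposition with $p=p_n$ in place of $q$. As before, since $w\lesssim L$, we may assume that $f$ is supported in $B(0,L)$ and multiply the output by $\beta_0(|z|/4KL)$. We may also insert $\beta_0(t/K\rho)$ in \eqref{rep}. By \eqref{lens}, the operator is then an integral in $(t,\xi)$ with phase
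\[
\Phi=z\cdot\xi+\lambda t-s|\xi+Jz/2|^2,\qquad s=\tan t .
\]
Let $\beta\in C_c^\infty((\frac14,4))$ equal $1$ on $[\frac12,2]$. Where $\beta(|\xi|/\sqrt\lambda)\ne1$, we have $|\partial_t\Phi|\sim\lambda+|\xi|^2$, and the higher $t$-derivatives are no larger. Since $\lambda\rho\ge\lambda^{1/4}$, integration by parts in $t$ shows that this region is negligible. So we insert $\beta(|\xi|/\sqrt\lambda)$ as well.

The main step is a change of the time variable. Put
\[
h=\frac{Jz\cdot\xi}{2\sqrt\lambda},\qquad\Gamma=\sqrt\lambda-h+|\xi|\sim\sqrt\lambda .
\]
Then $\lambda-|\xi|^2-Jz\cdot\xi=\Gamma(\sqrt\lambda-h-|\xi|)-h^2$. With $\tau=s\Gamma$ the phase becomes
\[
\Phi=R_\tau z\cdot\xi-\tau|\xi|+\tau\sqrt\lambda+\Psi,\qquad R_\tau=I-\frac\tau{2\sqrt\lambda}J,
\]
where
\[
\Psi=\lambda(\arctan s-s)-s\big(h^2+\tfrac14|z|^2\big),\qquad s=\tau/\Gamma .
\]
Choose $\widetilde\beta\in C_c^\infty((0,\infty))$ with $\widetilde\beta\beta=\beta$, and put $f_\tau=e^{-i\tau|D|}\widetilde\beta(|D|/\sqrt\lambda)f$. The operator takes the form
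\begin{equation}\label{wave}
\frac1L\int_{|\tau|\lesssim KL}e^{i\tau\sqrt\lambda}\,(2\pi)^{-n}\int e^{iR_\tau z\cdot\xi}\,b_\tau(z,\xi)\widehat{f_\tau}(\xi)\,d\xi\,d\tau .
\end{equation}
Here $b_\tau$ is $\sqrt\lambda\,\Gamma^{-1}(1+s^2)^{\frac n4-1}\phi(t/\rho)e^{i\Psi}$ times the three cutoffs.

Fix $\tau$, and use the variables $z/L$ and $\xi/\sqrt\lambda$. On the support of $b_\tau$, the functions $\Gamma/\sqrt\lambda$, $s/\rho$ and $\Psi/(\lambda\rho^3)$ have derivatives $O(K^C)$ up to order $N_0$. With $\Theta=1+\lambda\rho^3$ it follows that
\[
|\partial_z^\alpha\partial_\xi^\beta b_\tau|\lessapprox(\Theta/L)^{|\alpha|}(\Theta/\sqrt\lambda)^{|\beta|}.
\]
We have $\Theta/\sqrt\lambda=w$. The hypothesis $\rho\le\lambda^{-1/5}$ gives $\Theta^2\le4\lambda\rho$, that is, $\Theta/L\le4/w$. Also $R_\tau$ is a similarity of ratio $\sim1$. By Lemma \ref{psido}, the norm $\|A_w\,\cdot\,\|_p$ of \eqref{wave} is therefore
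\[
\lessapprox\frac1L\int_{|\tau|\lesssim KL}\|A_wf_\tau\|_p\,d\tau .
\]
By the Marcinkiewicz-Zygmund theorem, (E1) holds for Hilbert space valued functions. Rescale it and apply it to $z\mapsto f(z+\cdot)\in L^2(B(0,w))$. Since $f\mapsto f_\tau$ commutes with translations, the last display is $\lessapprox\|A_wf\|_p$. \qed

\subsection{Proof of Proposition \ref{flat}}
Let $F(x,s)=e^{is\Delta}f(x)$ and $R=\lambda^2$. Expand $f=\sum c_T\psi_T$ in the frame of Section \ref{packets} with $r=1$. By hypothesis, the terms with $|z_T|+|\xi_T|>R$ have negligible sum, and we omit them.

Divide $\R^n\times[-1,1]$ into \emph{cells}, each the product of a unit cube and an interval of length $\sim1/R$. We identify $T$ with the union of the cells meeting $\{|x-z_T-2s\xi_T|\le K\}$. Then $e^{is\Delta}\psi_T$ is negligible off $T$.

We use the refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite[Theorem 4.2]{GIOW}. After parabolic rescaling it reads as follows. Let $p=2(n+2)/n$, and let the numbers $|c_T|$, $T\in\mathbb W$, be comparable. If $Y$ is a union of cells, each contained in at most $m\ge1$ members of $\mathbb W$, then
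\begin{equation}\label{dec}
\int_Y\Big|\sum_{T\in\mathbb W}c_Te^{is\Delta}\psi_T\Big|^p\lessapprox m^{\frac p2-1}\sum_{T\in\mathbb W}|c_T|^p .
\end{equation}

Put $G^2=\sum|c_T|^2\mathbf 1_T$ and $\mathcal N=\sup_{\sigma>0}\sigma^q|\{G>\sigma\}|$. By the frame bound, $A_1e^{is\Delta}f\lesssim G$ up to a negligible term. Both $G$ and the measure of its support are at most $\lambda^C$. Hence $\|G\|_q^q\lesssim1+\mathcal N\log\lambda$, and it suffices to show $\mathcal N\lessapprox1$.

We may assume $\mathcal N\ge1$. Choose $\sigma$ so that $V=|\{G>\sigma\}|\ge\mathcal N\sigma^{-q}/2$. Both $\sigma$ and $V$ lie in $[\lambda^{-C},\lambda^C]$. Let $\sigma'=K^{n+3}\sigma$. Call $T$ \emph{heavy} if $G>\sigma'$ on at least half of $T$, and \emph{light} otherwise. Since $q<2$,
\begin{equation}\label{light}
\sum_{T\text{ light}}|c_T|^2\lesssim\int_{G\le\sigma'}G^2\lesssim\mathcal N(\sigma')^{2-q}\lessapprox\sigma^2V .
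\end{equation}

Let $X$ be the union of $\{G>\sigma'\}$ and the heavy tubes. By (E4) in the variables $(x/R,s)$,
\[
|X|\lesssim K\,|\{G>\sigma'\}|\lesssim K^{-n-2}V .
\]
We take neighborhoods in the metric $|x|+R|s|$. Since $X$ is a union of cells, its $5K$-neighborhood has measure $O(V/K)$. Remove this neighborhood from $\{G>\sigma\}$ to get a set $\Omega$ with $|\Omega|\ge V/2$. Let $\Omega^*$ be the union of the cells within distance $3K$ of $\Omega$. It is disjoint from $X$.

On $\Omega^*$ the heavy packets are negligible. Each cell of $\Omega^*$ lies in $O((\sigma'/c)^2)$ tubes with $|c_T|\sim c$, and light tubes have $|c_T|\le\sigma'$. Apply \eqref{dec} to $O(\log\lambda)$ dyadic values of $c$, and bound the smaller coefficients trivially. With \eqref{light} this gives
\begin{equation}\label{up}
\int_{\Omega^*}|F|^p\lessapprox\sigma^pV .
\end{equation}

On the other hand, let $(x,s)\in\Omega$. Bessel's inequality for the packets through this point gives $\sigma<G(x,s)\le\|F(\cdot,s)\|_{L^2(B(x,3K))}$, up to a negligible term. Squaring and integrating over $\Omega$, we obtain
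\begin{equation}\label{down}
\sigma^2V\lessapprox\int_{\Omega^*}|F|^2 .
\end{equation}

Write $2=\theta q+(1-\theta)p$. Since $\int|F|^q\le1$, H\"older's inequality with \eqref{up} and \eqref{down} gives $\sigma^2V\lessapprox(\sigma^pV)^{1-\theta}$. This says $(\sigma^qV)^\theta\lessapprox1$, so $\mathcal N\lessapprox1$. \qed

\section{Lower bound on the summability index of $S_\lambda^\delta(\cL)$}\label{sec4}

The following completes the proof of Theorem \ref{main}.

\begin{prop}\label{nec}
Let $d\ge2$ and $\delta\ge0$. If \eqref{unif} holds, then $\delta\ge\delta(2d,p)$ and $\delta\ge\frac15\delta(2d+1,p)$.
\end{prop}

The second inequality comes from a lower bound for single projections.

\begin{lem}\label{example}
Let $d\ge2$ and $2<p<\infty$. For every large $\lambda$ there is an eigenvalue $\mu=\lambda+O(\sqrt\lambda)$ such that
\[
\lambda^{\frac15((n+1)\kappa_p-\frac12)}\lessapprox\|\Pi_\mu\|_p .
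\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{nec}]
The first inequality follows from \cite{KST}. It implies the second for $p=1,2,\infty$. By duality we may therefore assume $2<p<\infty$. As in \cite[Lemma 4.3]{LR}, let $H$ be the Weyl derivative of $\beta_0$ of order $\delta+1$. It is integrable and supported in $(-\infty,1]$, and
\[
\Pi_\mu=\beta_0(\cL-\mu)=c_\delta\int_0^\infty H(t-\mu)\,t^\delta S_t^\delta(\cL)\,dt .
\]
So $\|\Pi_\mu\|_p\lesssim\mu^\delta$, and we apply Lemma \ref{example}.
\end{proof}

It remains to prove Lemma \ref{example}. Throughout, $r=\lambda^{-1/5}$.

\subsection{A family of circles}
After dilation by $(2\sqrt\lambda)^{-1}$, the orbits of energy $\lambda$ are
\[
s\mapsto(I-sJ)^{-1}(a+sb),\qquad|b+Ja|=1 .
\]
In $\mathbb C^2\subset\mathbb C^d$ take the real orthonormal basis
\[
\be_1=(1,0),\quad\be_2=(i,1)/\sqrt2,\quad\be_3=(i,-1)/\sqrt2,\quad\be_4=(0,i).
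\]
Then $J\be_1=(\be_2+\be_3)/\sqrt2$. Let $P$ be the real span of $\be_1,\be_2$. For small $\alpha=\alpha_1\be_1+\alpha_2\be_2$ and small $\theta\in\R$, put $\zeta=(\alpha,\theta)$ and
\[
a=\alpha+|\alpha|^2\be_4,\qquad b=\beta+2(\alpha\cdot\beta)\be_4,\qquad\beta=\varrho\,\be_1+\theta\be_2 .
\]
Here $\varrho=\varrho(\zeta)$ is the smooth solution of $|b+Ja|=1$ with $\varrho(0)=1$. At $\zeta=0$ we have $d\varrho=d\alpha_2/\sqrt2$. Let $Z(\zeta,s)=(I-sJ)^{-1}(a+sb)$. We need two properties of this family.

\emph{The circles spread out for $s\sim1$.} At $\zeta=0$, the derivatives of $Z$ in $\alpha_1,\alpha_2,\theta,s$, multiplied by $I-sJ$, are
\[
\be_1+2s\be_4,\qquad\be_2+\frac s{\sqrt2}\be_1,\qquad s\be_2,\qquad\frac{\be_1+sJ\be_1}{1+s^2}.
\]
They are independent for $s\ne0$. So for a small $c>0$, the map $Z$ is bi-Lipschitz on $\{|\alpha|,|\theta|\le c\}\times I_1$, where $I_1=[\frac14,\frac14+c]$. From now on $d\zeta$ is the uniform probability measure on $\{|\alpha|\le r,\ |\theta|\le c\}$. On this set $|b|$ and $|\beta|$ are $1+O(r)$.

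\emph{The circles are compressed for $s\in I_0=[0,r]$.} Let $s\in I_0$ and $|s'-s|\lesssim r^2$. With $y=\alpha+s'\beta\in P$ we have
\begin{equation}\label{quad}
a+s'b=y+\big(|y|^2-s'^2|\beta|^2\big)\be_4=y+(|y|^2-s^2)\be_4+O(r^3).
\end{equation}
Consider the set
\[
\Sigma=\big\{(I-sJ)^{-1}\big(y+(|y|^2-s^2)\be_4\big):\ y\in P,\ |y|\le3r,\ s\in I_0\big\}.
\]
Its parametrization has $y$-derivative $O(1)$ and $s$-derivative $O(r)$. Take an $r^3$-net in $y$ and an $r^2$-net in $s$. This shows that
\begin{equation}\label{cover}
\Sigma\text{ is covered by }O(r^{-5})\text{ balls of radius }r^3 .
\end{equation}

\subsection{Proof of Lemma \ref{example}}
Write $x_\parallel$ and $x_\perp$ for the components of $x\in\R^n$ along and orthogonal to $b$. Let
\[
g_\zeta(z)=e^{i\sqrt\lambda\,b\cdot z}\gamma(z-2\sqrt\lambda\,a),\qquad\gamma(x)=c_nr^{-\frac{n-1}4}\exp\Big(-\frac{x_\parallel^2}4-\frac{|x_\perp|^2}{4r}\Big),
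\]
normalized so that $\|g_\zeta\|_2=1$. The unit vector $v=b+Ja$ equals $b/|b|+O(r)$. After a twisted translation we find
\[
\|(\cL-\lambda)g_\zeta\|_2=\big\|2\sqrt\lambda\,v\cdot(D+\tfrac12Jx)\gamma+\cL\gamma\big\|_2\lesssim\sqrt\lambda+r^{-1}\lesssim\sqrt\lambda .
\]
So half of the mass of each $g_\zeta$ lies in the eigenspaces with $|\mu-\lambda|\le C\sqrt\lambda$. For one such $\mu$,
\begin{equation}\label{mass}
\int\|\Pi_\mu g_\zeta\|_2^2\,d\zeta\gtrsim\lambda^{-1/2}.
\end{equation}

For $k=0,1$ and with $t=\arctan s$, put
\[
F_\zeta^k=\frac1{|I_k|}\int_{I_k}e^{it(\mu-\cL)}g_\zeta\,ds,\qquad\mathbf F_k=\Big(\int|F_\zeta^k|^2d\zeta\Big)^{1/2}.
\]
Then $\Pi_\mu F^k_\zeta=\Pi_\mu g_\zeta$. By \eqref{mass} and the Marcinkiewicz-Zygmund theorem,
\begin{equation}\label{pair}
\lambda^{-1/2}\lesssim\int\langle\Pi_\mu F_\zeta^1,F_\zeta^0\rangle\,d\zeta\le\|\Pi_\mu\|_p\|\mathbf F_1\|_p\|\mathbf F_0\|_{p'}.
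\end{equation}

Let $0\le s\le\frac12$. Put $W=\sqrt r+s/\sqrt r$ and $x=(I-sJ)z-2\sqrt\lambda(a+sb)$. By \eqref{lens} and the free evolution of a Gaussian,
\[
|e^{-it\cL}g_\zeta(z)|\lesssim W^{-\frac{n-1}2}\exp\big(-c'(x_\parallel^2+|x_\perp|^2/W^2)\big).
\]
This is negligible outside $\Omega_\zeta(s)=\{z:|x_\parallel|\le K,\ |x_\perp|\le KW\}$.

If $z$ lies in some $\Omega_\zeta(s)$, then $|z|\le(1+o(1))\sqrt\lambda$. So $x_\parallel$ is an affine function of $s$ with slope of size $\gtrsim\sqrt\lambda$. Hence $z\in\Omega_\zeta(s)$ only for $s$ in a set of measure $O(K\lambda^{-1/2})$. Using this, and the Cauchy-Schwarz inequality for the first bound, we get
\begin{equation}\label{F}
\|\mathbf F_k\|_2^2\lessapprox\lambda^{-1/2}|I_k|^{-1},\qquad|F_\zeta^1|^2\lessapprox\lambda^{-1}r^{\frac{n-1}2}.
\end{equation}

Suppose $z\in\Omega_\zeta(s)$ with $s\in I_1$. Then $|z/(2\sqrt\lambda)-Z(\zeta,s)|\lesssim Kr^2$. For fixed $z$, the bi-Lipschitz property confines $\zeta$ to a ball of radius $CKr^2$. Such a ball has $d\zeta$-measure $\lessapprox r^4$. Thus $\|\mathbf F_1\|_\infty^2\lessapprox\lambda^{-1}r^{(n+7)/2}=\lambda^{-1/2}r^{n/2+6}$. By \eqref{F} and H\"older's inequality,
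\[
\|\mathbf F_1\|_p\lessapprox\lambda^{-1/4}\,r^{(\frac n2+6)\kappa_p}.
\]

Suppose $z\in\Omega_\zeta(s)$ with $s\in I_0$. Then $(I-sJ)z/(2\sqrt\lambda)=a+s'b+O(Kr^3)$ with $|s'-s|\lesssim Kr^{5/2}$. By \eqref{quad}, the point $z/(2\sqrt\lambda)$ is within $CKr^3$ of $\Sigma$. By \eqref{cover}, $\mathbf F_0$ is negligible outside a set of measure $\lessapprox\lambda^{n/2}r^{3n-5}=r^{n/2-5}$. By \eqref{F} and H\"older's inequality,
\[
\|\mathbf F_0\|_{p'}\lessapprox\lambda^{-1/4}r^{-1/2}\,r^{(\frac n2-5)\kappa_p}.
\]

Inserting both bounds in \eqref{pair} gives $r^{\frac12-(n+1)\kappa_p}\lessapprox\|\Pi_\mu\|_p$, as required. \qed

\begin{thebibliography}{99}
\bibitem{B91} J. Bourgain, \emph{$L^p$-estimates for oscillatory integrals in several variables}, Geom. Funct. Anal. 1 (1991).
\bibitem{Co} M. Cowling, \emph{A remark on twisted convolution}, Rend. Circ. Mat. Palermo (2), Suppl. 1 (1981).
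\bibitem{GWZ} S. Guo, H. Wang, R. Zhang, \emph{A dichotomy for H\"ormander-type oscillatory integral operators}, Invent. Math. 238 (2024).
\bibitem{GHI} L. Guth, J. Hickman, M. Iliopoulou, \emph{Sharp estimates for oscillatory integral operators via polynomial partitioning}, Acta Math. 223 (2019).
\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou, H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).
\bibitem{JLR} E. Jeong, S. Lee, J. Ryu, \emph{Bochner-Riesz mean for the twisted Laplacian in $\R^2$}, arXiv:2310.12604.
\bibitem{KST} C. Kenig, R. Stanton, P. Tomas, \emph{Divergence of eigenfunction expansions}, J. Funct. Anal. 46 (1982).
\bibitem{KR} H. Koch, F. Ricci, \emph{Spectral projections for the twisted Laplacian}, Studia Math. 180 (2007).
\bibitem{LR} S. Lee, J. Ryu, \emph{Bochner-Riesz means for the Hermite and special Hermite expansions}, arXiv:2104.09826.
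\bibitem{Na} A. Nadjimzadah, \emph{Lifting curved Kakeya sets to linear Kakeya sets}, arXiv:2609.06299.
\bibitem{OAI} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, preprint, October 25, 2026.
\bibitem{Ro} K. Rogers, \emph{A local smoothing estimate for the Schr\"odinger equation}, Adv. Math. 219 (2008).
\bibitem{SZ} K. Stempak, J. Zienkiewicz, \emph{Twisted convolution and Riesz means}, J. Anal. Math. 76 (1998).
\bibitem{T99} T. Tao, \emph{The Bochner-Riesz conjecture implies the restriction conjecture}, Duke Math. J. 96 (1999).
\bibitem{Te} F. Temur, \emph{The square function estimates for cones in arbitrary dimensions and elliptic quadrics}, arXiv:2611.07085.
\bibitem{Th93} S. Thangavelu, \emph{Lectures on Hermite and Laguerre expansions}, Princeton Univ. Press, 1993.
\bibitem{Th98} S. Thangavelu, \emph{Hermite and special Hermite expansions revisited}, Duke Math. J. 94 (1998).
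\bibitem{W01} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. 153 (2001).
\bibitem{Zh} C. Zhang, \emph{Bochner-Riesz means and the Lusin conjecture on closed manifolds}, arXiv:2612.26928.
\end{thebibliography}

\end{document}
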